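\documentclass[11pt,oneside]{book}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{con}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\begin{center}
\huge\textbf{Density of rational points on abelian varieties and a Roth theorem for abelian logarithms}
\end{center}
\begin{center}
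Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Abstract}
Let $A$ be a simple abelian variety of dimension $g$ over a real number field. Mazur conjectured that the rational points of $A$, if infinite in number, are dense in $A(\R)^o$. Waldschmidt conjectured that the points of height at most $h$ fill $A(\R)^o$ at a rate which is a power of $h$. For general $A$ the known rates are weaker than every power. We obtain a power rate as soon as the rank exceeds $2g^2$, with an exponent which grows linearly in the rank. The main tool is a theorem of Roth type for matrices of abelian logarithms. Over $\Q$ the results read as follows.

\medskip
\noindent\textit{Let $A$ be simple over $\Q$, of rank $\ell>2g^2$. Then every point of $A(\R)^o$ lies within distance $O(h^{-\kappa+\varepsilon})$ of a rational point of height at most $h$, where $\kappa=(\ell-2g^2)/(4g(g+1))$.}

\medskip
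\noindent\textit{Let $A$ be simple over $\Q$ and let $u_1,\dots,u_\ell$ be logarithms of independent rational points. Then there are only finitely many integral linear forms $a$ such that each $a(u_j)$ is within $|a|^{-2g/\ell-\varepsilon}$ of an integer.}

\medskip
\noindent Weil restriction gives a version for complex points. We also explain how the recently announced period theorem answers Momot's density conjectures for finitely generated subgroups of abelian varieties, and we disprove his conjecture for general commutative groups.

\tableofcontents

\chapter{Introduction}

\section{Rational points in the real topology and the conjectures of Mazur and Waldschmidt}

Let $A$ be a simple abelian variety of dimension $g$ over a number field $K\subset\R$, and let $\ell$ be the rank of $A(K)$. The identity component $A(\R)^o$ is a real torus of dimension $g$. One may ask whether the rational points fill this torus, and how fast they do so. We review the two questions in turn.

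\subsection{Mazur's conjecture}
Mazur \cite{Mazur} made several conjectures on the closure of the rational points of a variety in its real points. The most general ones are now known to be false \cite{CSS,BB}. The case of abelian varieties is the following.

\begin{con}\label{con:mazur}
If $\ell\geq1$, then the closure of $A(K)$ contains $A(\R)^o$.
\end{con}

Waldschmidt \cite{W94} proved this for $\ell\geq g^2-g+1$. Momot \cite{Momot} combined transcendence theory with Weil restriction and proposed versions for complex points and for general commutative groups. Further variants are discussed by Prasad \cite{Prasad}.

\subsection{The period theorem}
In December 2026 OpenAI \cite{OAIper} announced a theorem on the transcendence degree of periods which covers $1$-motives; see the account in \cite{Xiang}. Conjecture \ref{con:mazur} follows from it in a few lines, as we record in Sect.~\ref{sec:small}. A statement of algebraic independence, however, says nothing on the height which is needed to reach a given real point.

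\subsection{Waldschmidt's conjecture}
Let $\eta(h)$ be the least number such that every point of $A(\R)^o$ is within distance $\eta(h)$ of a rational point of canonical height at most $h$. There are about $h^{\ell/2}$ such points, so $\eta(h)\gg h^{-\ell/2g}$. Waldschmidt \cite[Conj.~1.1]{W99} conjectured that this is essentially the truth.

\begin{con}\label{con:wald}
For every $\varepsilon>0$ one has $\eta(h)\ll h^{-\ell/2g+\varepsilon}$.
\end{con}

When $\ell$ is large compared with $g^2$, he obtained an effective bound of the shape $\exp(-c(\log h)^{\vartheta})$ with $\vartheta<1$. Fishman, Lambert, Merrill and Simmons \cite{FLMS} showed that the conjecture holds if and only if a certain matrix is not very well approximable.

\subsection{What is left?}
For elliptic curves, lower bounds for linear forms in logarithms give a small power of $h$. For a general abelian variety of dimension $g\geq2$ one needs lower bounds for determinants of logarithms instead. To our knowledge no power of $h$ was known in this case, however large the rank.

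We prove such a bound over every real number field when $\ell>2g^2$. We do not prove Conjecture \ref{con:wald}. For $K=\Q$ and large $\ell$ our exponent is smaller than the predicted one by a factor of about $2(g+1)$. With real multiplication the factor is about $4$.

\section{From integral linear forms to density of rational points}

The obstruction to density is a character of $A(\R)^o$ which is almost trivial on $A(K)$. Such a character is a real linear form $\xi$ on $\Lie A$ whose values at the logarithms $u_j$ of the generators are close to integers. The coefficients of $\xi$ are built from periods, so one cannot differentiate an auxiliary function along the graph of $\xi$ and keep algebraic values.

We get around this by replacing a multiple of $\xi$ with a nearby integral form $a$. Dirichlet's theorem provides an error of size $|a|^{-1/g}$, and no better. So the replacement is useful only if one has a lower bound with an exponent below $1/g$. Our approximation theorem has the exponent $2g/\ell$.

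\subsection{An example}
Take an abelian surface over $\Q$ of rank $32$, and ignore constants and $\varepsilon$. Suppose that $|\xi|=Y$ and that all $\xi(u_j)$ are within $R^{-3}$ of integers. There are a positive integer $q\leq R^2$ and an integral form $a$ with $|q\xi-a|\leq R^{-1}$. Then $|a|\leq R^2Y$, and all $a(u_j)$ are within $R^{-1}$ of integers. The approximation theorem gives $R\leq(R^2Y)^{1/8}$, that is, $R^{-3}\geq Y^{-1/2}$. Fourier analysis turns this into $\eta(h)\ll h^{-1+\varepsilon}$.

\subsection{The origins}
The approximation theorem is proved with an interpolation determinant, in the sense of Laurent, which involves many approximations of widely separated sizes. This method comes from OpenAI's proof that $\pi$ has irrationality exponent $2$ \cite{OAIpi}. From there we take the passage from an inequality for curves to an interpolation theorem, the truncation of the logarithm, and the expansion of the rows in transverse directions. Chudnovsky adapted the method to the curve $y^2=x^3-x$ \cite{Ch1} and to linear forms in logarithms of rational numbers \cite{Ch2}. The multiplicity estimates are those of Philippon \cite{Phil} and of Faltings' product theorem \cite{Falt}.

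Three things are added here. The first is an interpolation theorem on $A\times\mathbb{G}_a^m$ with leaves of dimension $g$, in which the simplicity of $A$ replaces every hypothesis on the additive coordinates of the points. The second is the resulting bound for a whole matrix of logarithms. The third is the reduction of the density problem to this bound.

\section{Outline of the paper}
Ch.~\ref{ch:results} states the two main theorems. Ch.~\ref{ch:interp} is purely geometric and proves the interpolation theorem. Ch.~\ref{ch:proof} proves the approximation theorem. In Ch.~\ref{ch:appl} we deduce the density theorem and its variants, and then turn to the conjectures of \cite{Momot}. The period theorem is used in Sect.~\ref{sec:small} only.

\section{List of definitions and symbols}
\begin{center}
\begin{tabular}{ll}
$K$, $d$, $\OO_K$ & a number field in $\R$, its degree, its ring of integers\\
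$\sigma$ & an embedding of $K$ into $\C$; the inclusion is $\mathrm{id}$\\
$|x|$ & the maximum norm of a vector, or the length of a multi-index\\
$\|x\|$ & the distance from a number $x$ to $\Z$\\
$\N$ & the non-negative integers\\
$\|\xi\|_\Gamma$, $\eta_\Gamma(h)$, $D_\Gamma(h)$ & Sect.~\ref{sec:dens}\\
transversal form, weight, order & Sect.~\ref{sec:interp}
\end{tabular}
\end{center}

\chapter{Approximation and density}\label{ch:results}

\textbf{Setting.} We fix a number field $K\subset\R$ of degree $d$ and an abelian variety $A$ over $K$ of dimension $g\geq1$ which is simple over $K$. It need not be absolutely simple. A basis of $\Lie A$ over $K$ gives coordinates $z=(z_1,\dots,z_g)$ and an exponential map $\exp_A:\C^g\to A(\C)$. A vector $a\in\C^g$ is identified with the linear form $a(z)=\sum a_kz_k$.

\section{The approximation theorem}

\begin{theorem}\label{thm:roth}
Let $\gamma_1,\dots,\gamma_\ell\in A(K)$ be linearly independent over $\Z$, and let $u_j\in\C^g$ satisfy $\exp_A(u_j)=\gamma_j$. Let $\lambda>2g/\ell$. Then for all sufficiently large $Q$ there is no pair $(a,b)\in\OO_K^g\times\OO_K^\ell$ such that
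\begin{equation}\label{eq:system}
0<|a|\leq Q,\qquad \max_j|a(u_j)-b_j|\leq Q^{-\lambda},\qquad |\sigma a|,|\sigma b|\leq1\ \ (\sigma\neq\mathrm{id}).
\end{equation}
\end{theorem}

For $K=\Q$ the last condition is empty. If moreover the $u_j$ are real, Dirichlet's theorem shows that the assertion fails for $\lambda<g/\ell$. As in Roth's theorem, the threshold for $Q$ is not effective.

\section{The density theorem}\label{sec:dens}

Let $\Gamma\subset A(K)$ be a subgroup of rank $\ell$ and put $\Gamma^o=\Gamma\cap A(\R)^o$. We have $A(\R)^o=\R^g/\Lambda$, where $\Lambda=\R^g\cap\ker\exp_A$. The characters of this torus correspond to the elements of
\[
\Lambda^\vee=\{\xi\in\R^g:\ \xi(\Lambda)\subset\Z\}.
\]
Choose $\gamma_1,\dots,\gamma_\ell\in\Gamma^o$ which form a basis modulo torsion, and logarithms $u_j\in\R^g$ of these points. Put
\[
\|\xi\|_\Gamma=\max_j\|\xi(u_j)\|.
\]
Let $\hat h$ be the canonical height of an ample symmetric line bundle, and let $\Gamma^o(h)$ be the set of $\gamma\in\Gamma^o$ with $\hat h(\gamma)\leq h$. We write $\eta_\Gamma(h)$ for the largest distance from a point of $\R^g/\Lambda$ to $\Gamma^o(h)$. We write $D_\Gamma(h)$ for the discrepancy of $\Gamma^o(h)$ with respect to the boxes defined by a fixed basis of $\Lambda$.

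Finally, let $e$ be the rank over $\Z$ of some subring of $\mathrm{End}_K(A)$ which maps $\Gamma$ into itself. One may always take $e=1$.

\begin{theorem}\label{thm:main}
Assume that $e\ell>2g^2$ and put
\[
\omega=\frac{de(\ell+2g)}{e\ell-2g^2}-1 .
\]
Then the following hold for every $\varepsilon>0$.
\begin{enumerate}
\item $\|\xi\|_\Gamma\gg|\xi|^{-\omega-\varepsilon}$ for all non-zero $\xi\in\Lambda^\vee$.
\item $\eta_\Gamma(h)\ll h^{-1/(2\omega)+\varepsilon}$ for $h\geq1$.
\item $D_\Gamma(h)\ll h^{-1/(2\omega+2)+\varepsilon}$ for $h\geq1$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $K=\Q$ the exponent in Statement 2 is
\[
\frac1{2\omega}=\frac{e\ell-2g^2}{4g(g+e)} .
\]
The choice $e=1$ gives the exponent in the abstract. If $A$ has real multiplication over $\Q$ by a field of degree $g$ and $\Gamma=A(\Q)$, we may take $e=g$ and obtain $(\ell-2g)/(8g)$. For $d>1$ an exponent which grows linearly with $\ell$ is given in Corollary \ref{cor:res}.
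\end{remark}

\chapter{Interpolation with separated weights}\label{ch:interp}

\section{Statement of the interpolation theorem}\label{sec:interp}

In this chapter $A$ is any complex abelian variety of dimension $g\geq1$, with linear coordinates $z$ on $\Lie A$. Let $L$ be a very ample line bundle on $A$, of degree $\delta=(L^g)$. We call a linear form on $\Lie A$ \textit{transversal} if it is non-zero on the Lie algebra of every non-zero abelian subvariety.

Fix positive integers $m,S,v,w_0$ and a rational number $\theta\in(0,1)$. Put $n=g+m$ and assume that
\begin{equation}\label{eq:volume}
3S\,(w_0/v)^g\,\theta^m\leq1,\qquad w_0/v>3n^2\delta .
\end{equation}
Let $G=A\times\mathbb{G}_a^m$, with coordinates $X_1,\dots,X_m$ on the second factor. Let $a_1,\dots,a_m$ be linear forms on $\Lie A$, and let $w=(w_1,\dots,w_m)$ be a vector of positive integers.

Near a point $(\gamma,c)\in G$ we use the coordinates $(z,x)$ given by
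\[
(z,x)\longmapsto\big(\gamma+\exp_Az,\ (c_i+a_i(z)+x_i)_{1\leq i\leq m}\big).
\]
We give the \textit{weight} $v$ to each $z_k$ and the weight $w_i/\theta$ to $x_i$. The \textit{order} of a power series is the least weight of a monomial which occurs in it. Let $R_H$ be the quotient of $\C[[z,x]]$ by the series of order at least $H$. For $H$ divisible by $w_0$ put
\[
V_H=H^0\big(A,L^{H/w_0}\big)\otimes\big\langle X^\alpha:\ w\cdot\alpha\leq H\big\rangle .
\]
Once $L$ is trivialized near $\gamma$, Taylor expansion at $(\gamma,c)$ maps $V_H$ to $R_H$.

\begin{theorem}\label{thm:interp}
There is a number $c_*\geq1$, depending only on $A,L,m,v,w_0,\theta$, with the following property. Assume that
\begin{equation}\label{eq:sep}
w_1>c_*,\qquad w_{i+1}>c_*w_i\quad(1\leq i<m),
\end{equation}
and that $a_1,\dots,a_m$ are transversal. Let $P_1,\dots,P_S\in G$ have pairwise distinct images in $A$. Then there is a positive integer $H_0$ such that the Taylor map $V_H\to R_H^{\,S}$ at $P_1,\dots,P_S$ is surjective for all large multiples $H$ of $H_0$.
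\end{theorem}

Note that $c_*$ depends neither on the forms nor on the points. We shall first bound how often a curve can pass through the $P_j$, and then apply a vanishing theorem.

\section{Two multiplicity estimates}

The following lemma is standard \cite{Phil,Falt}. We include its short proof.

\begin{lemma}\label{lem:mult}
Let $\mathcal X$ be a smooth projective variety and $\mathcal M$ a globally generated line bundle on it. Let $Y$ be an irreducible component, of codimension $r\geq1$, of the common zero set of some sections of $\mathcal M$. Let $(\OO,\mathfrak m)$ be the local ring of $\mathcal X$ at the generic point of $Y$, and let $\mathfrak b\subset\OO$ be the ideal generated by these sections.
\begin{enumerate}
\item If $\mathcal N$ is a product of $\dim Y$ classes of globally generated line bundles, then
\[
\length(\OO/\mathfrak b)\cdot(\mathcal N\cdot Y)\leq(\mathcal N\cdot\mathcal M^r).
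\]
\item Let $\mathfrak d_1,\dots,\mathfrak d_r$ be commuting derivations of $\OO$ which give a basis of the normal space of $Y$. Let $\Sigma\subset\N^r$ be finite and stable under decreasing coordinates. If $\mathfrak d^\nu\mathfrak b\subset\mathfrak m$ for all $\nu\in\Sigma$, then $\length(\OO/\mathfrak b)\geq\#\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $W_0=\mathcal X$. Suppose that $W_i$ is an effective cycle of codimension $i<r$ whose components all contain $Y$. None of them lies in the common zero set. So some linear combination $f_{i+1}$ of the sections vanishes on none of them. Let $W_{i+1}$ be the part of $\mathrm{div}(f_{i+1})\cdot W_i$ whose components contain $Y$. The discarded part is effective, so $(\mathcal N\cdot\mathcal M^{r-i}\cdot W_i)$ does not increase with $i$. As $\OO$ is regular, $W_r$ is $Y$ with multiplicity $\length\OO/(f_1,\dots,f_r)\geq\length\OO/\mathfrak b$. This is Statement 1.

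For Statement 2 list $\Sigma$ as $\nu_1,\nu_2,\dots$ by increasing length. By Leibniz' rule
\[
\mathfrak b_i=\{f\in\OO:\ \mathfrak d^{\nu_1}f,\dots,\mathfrak d^{\nu_i}f\in\mathfrak m\}
\]
is an ideal, and it contains $\mathfrak b$. Choose $y_1,\dots,y_r\in\mathfrak m$ such that $(\mathfrak d_ky_l)$ is the identity matrix modulo $\mathfrak m$. Then $y^{\nu_i}$ lies in $\mathfrak b_{i-1}$ but not in $\mathfrak b_i$. So the chain $\OO=\mathfrak b_0\supset\mathfrak b_1\supset\cdots$ is strict.
\end{proof}

\section{The inequality for curves}

Let $C\subset G$ be an irreducible curve and $\widetilde C$ its smooth projective model. For $p\in\widetilde C$ put
\[
\pi_p=\max\Big(0,\ \max_i\frac{-\ord_pX_i}{w_i}\Big),\qquad\text{and let}\qquad
\deg C=\frac{\deg(L|_{\widetilde C})}{w_0}+\sum_p\pi_p .
\]
If $p$ lies over one of the points $P_j$, we use the coordinates $(z,x)$ at that point and put
\[
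\mu_p=\min\Big(\min_k\frac{\ord_pz_k}{v},\ \min_i\frac{\theta\ord_px_i}{w_i}\Big).
\]
A series of order at least $H$ then vanishes at $p$ with multiplicity at least $H\mu_p$. Let $\mu(C)$ be the sum of all $\mu_p$, and put $\epsilon=1/(3n)$.

\begin{prop}\label{prop:curve}
For a suitable $c_*$, the hypotheses of Theorem \ref{thm:interp} imply that $\deg C\geq(1+\epsilon)\mu(C)$ for every irreducible curve $C\subset G$.
\end{prop}

\begin{proof}
\textit{Step 1: vertical curves.} Suppose that $C$ lies in a fibre of $G\to A$. Then $C$ contains at most one of the $P_j$, say $(\gamma,c)$. Choose $i$ such that $X_i$ is not constant on $C$. On $C$ we have $x_i=X_i-c_i$, and this function has as many zeros as poles. Hence $\mu(C)\leq\theta\deg C$. By \eqref{eq:volume} we have $\theta^m\leq1/3$, whereas $(1+\epsilon)^m<3$. So $\theta(1+\epsilon)<1$, and the inequality holds for $C$.

From now on we assume that $C$ is not vertical and that $\deg C<(1+\epsilon)\mu(C)$. We shall derive a contradiction.

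\medskip
\textit{Step 2: a section of high order along $C$.} Let $H$ be large and divisible by $w_0,\dots,w_m$. As $H\to\infty$,
\begin{equation}\label{eq:dims}
\dim V_H\sim\frac{\delta\,H^n}{g!\,m!\,w_0^g\,w_1\cdots w_m},\qquad
\dim R_H\sim\frac{\theta^mH^n}{n!\,v^g\,w_1\cdots w_m}.
\end{equation}
Since $(1+3\epsilon)^n<3$, it follows from \eqref{eq:volume} that some non-zero $F\in V_H$ has order at least $(1+3\epsilon)H$ at every $P_j$.

The derivations $D_k=\partial/\partial z_k$ and $\partial_i=\partial/\partial x_i$ are invariant vector fields on $G$. Explicitly,
\[
\partial_i=\partial/\partial X_i,\qquad D_k=E_k+\sum_ia_{ik}\partial_i,
\]
where the $E_k$ are the invariant fields of $A$. We call these $n$ fields the \textit{frame}, and we give them the weights $w_i/\theta$ and $v$. For $U\subset A$ open, they preserve $\OO(U)\otimes\langle X^\alpha:w\cdot\alpha\leq H\rangle$.

Among the derivatives $D^\nu\partial^\beta F$ which do not vanish on $C$, choose one of least weight $\iota$. By Leibniz' rule and minimality, its restriction to $C$ is independent of the local trivialization of $L$. It is thus a non-zero rational section of $L^{H/w_0}$ on $\widetilde C$. Its pole at $p$ has multiplicity at most $H\pi_p$. Counting its zeros, we get
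\[
\big((1+3\epsilon)H-\iota\big)\,\mu(C)\leq H\deg C<(1+\epsilon)H\mu(C).
\]
Hence $\iota>2\epsilon H$.

For $1\leq l\leq n$ let $Z_l\subsetneq G$ be the closed set where $F$ has order at least $l\epsilon H/n$. Choose irreducible components $Y_l$ of $Z_l$ with $C\subset Y_n\subset\dots\subset Y_1$. Their dimensions lie between $1$ and $n-1$. So $Y_l=Y_{l+1}$ for some $l$. Call this variety $Y$, and let $r$ be its codimension. Let $Y_A$ be the closure of its image in $A$. Since $C$ is not vertical, $\dim Y_A>0$.

\medskip
\textit{Step 3: comparison of bases of the normal space.} Let $N_Y$ be the normal space of $Y$ at its generic point. Choose $I\subset\{1,\dots,m\}$ such that the $\partial_i$ with $i\in I$ form a basis of the span of $\partial_1,\dots,\partial_m$ in $N_Y$. Let $\mathcal B'$ be any basis of $N_Y$ taken from the frame, and put $I'=\{i:\partial_i\in\mathcal B'\}$. We claim that
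\begin{equation}\label{eq:compare}
\prod_{i\in I}w_i\leq c_*\prod_{i\in I'}w_i
\end{equation}
with a number $c_*\geq1$ depending only on $A,L,m,v,w_0,\theta$.

Embed $A$ by $L$, and work in a standard affine chart which meets $Y_A$. Let $\mathfrak b$ be the ideal generated, at the generic point of $Y$, by the derivatives of $F$ of weight less than $l\epsilon H/n$. Each $E_k$ raises the degree in the affine coordinates by a bounded amount. So these derivatives extend to sections of
\[
\mathcal M=L^{c_1H}\boxtimes\OO(H/w_1)\boxtimes\dots\boxtimes\OO(H/w_m)
\]
on $A\times(\mathbb P^1)^m$, where $c_1$ is an integer depending only on $A$ and $L$. The closure of $Y$ is a component of their zero set.

By the choice of $I$, the variety $Y_A$ has codimension $r-|I|$, and the projection of $Y$ to $Y_A\times\prod_{i\notin I}\mathbb P^1$ is dominant and generically finite. Let $\mathcal N$ be the product of $L^{\dim Y_A}$ and the hyperplane classes of the factors $\mathbb P^1$ with $i\notin I$. Then $(\mathcal N\cdot Y)\geq1$, and Statement 1 of Lemma \ref{lem:mult} gives
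\[
\length(\OO/\mathfrak b)\leq n!\,\delta\,c_1^g\,H^r\prod_{i\in I}w_i^{-1}.
\]
On the other hand $Y\subset Z_{l+1}$. Hence every monomial in the fields of $\mathcal B'$ of weight at most $\epsilon H/n$ maps $\mathfrak b$ into $\mathfrak m$. The number of these monomials is at least the volume of the corresponding simplex. So Statement 2 gives
\[
\length(\OO/\mathfrak b)\geq\frac1{n!}\Big(\frac{\epsilon\theta}{nv}\Big)^nH^r\prod_{i\in I'}w_i^{-1}.
\]
The two estimates prove \eqref{eq:compare}. This defines $c_*$.

\medskip
\textit{Step 4: some $\partial_i$ is not tangent to $Y$.} Otherwise $Y=Y_A\times\C^m$. The derivatives $D^\nu F$ with $v|\nu|<\epsilon H/n$ vanish on $Y$, and then so do all their derivatives with respect to the $X_i$. As $E_k=D_k-\sum a_{ik}\partial_i$, the $E^\nu F$ vanish on $Y$ for the same $\nu$. Thus each coefficient of $F$, viewed as a polynomial in $X$, has multiplicity at least $H/(3n^2v)$ at the points of $Y_A$. But a non-zero section of $L^{H/w_0}$ has multiplicity at most $\delta H/w_0$ at any point. This contradicts \eqref{eq:volume}.

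\medskip
\textit{Step 5: the contradiction.} Let $i$ be the largest index such that $\partial_i\neq0$ in $N_Y$. Choose $I$ as in Step 3 with $i\in I$. Complete the corresponding fields to a basis $\mathcal B$ of $N_Y$ by adding some of the $D_k$.

Suppose that the frame without $\partial_i$ still spans $N_Y$. Then we get another basis $\mathcal B'$ from $\mathcal B$ by exchanging $\partial_i$ for some $D_k$, or for some $\partial_{i'}$ with $i'<i$. Now \eqref{eq:compare} reads $w_i\leq c_*$ or $w_i\leq c_*w_{i'}$. Both contradict \eqref{eq:sep}.

Therefore the tangent space of $Y$ lies in the span of the other $n-1$ fields of the frame. This span is the kernel of $dX_i-a_i(dz)$. So $dX_i=a_i(dz)$ on $Y$. On a smooth projective model of $Y$ the right-hand side is a regular form. Hence $X_i$ has no poles there and is constant. It follows that the invariant form $a_i(dz)$ vanishes on $Y_A$.

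Let $B\neq0$ be the abelian subvariety generated by $Y_A-Y_A$. It is the image of a power of $Y_A$ under an alternating sum. The pull-back of $a_i(dz)$ under this map is zero. So $a_i$ vanishes on $\Lie B$, although it is transversal. This is the required contradiction.
\end{proof}

\section{Proof of the interpolation theorem}

Choose $H_0$ such that $H_0/v$, $H_0/w_0$ and all $H_0/w_i$ and $\theta H_0/w_i$ are integers. Embed $\C^m$ into a projective space by the monomials $X^\alpha$ with $w\cdot\alpha\leq H_0$, and let $\mathbf P$ be its closure. On $\mathcal X=A\times\mathbf P$ consider the ample line bundle $\mathcal L=L^{H_0/w_0}\boxtimes\OO(1)$. Let $\mathfrak a$ be the sheaf of functions which have order at least $H_0$ at every $P_j$. Let $\mathcal X'\to\mathcal X$ be the blow-up of $\mathfrak a$, with exceptional divisor $E$.

If $C'$ is the strict transform of the closure of a curve $C\subset G$, then
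\[
(\mathcal L\cdot C')=H_0\deg C,\qquad(E\cdot C')=H_0\,\mu(C).
\]
Indeed, in both cases the extreme multiplicities are attained by pure powers of the coordinates. By Proposition \ref{prop:curve}, the class $\mathcal L-(1+\epsilon)E$ has non-negative degree on $C'$. It has positive degree on curves over $\mathcal X\setminus G$, which do not meet $E$. It also has positive degree on contracted curves, because $-E$ is relatively ample. So this class is nef.

The class $\mathcal L-tE$ is ample for small rational $t>0$. Hence the convex combination $\mathcal L-E$ is ample. By Serre's vanishing theorem and \cite[Lemma 5.4.24]{Laz}, for all large $k$ we have
\[
H^1(\mathcal X,\mathcal L^k\otimes\mathfrak a^k)=H^1\big(\mathcal X',k(\mathcal L-E)\big)=0 .
\]
So $H^0(\mathcal X,\mathcal L^k)$ maps onto the sections of $\mathcal L^k\otimes\OO/\mathfrak a^k$. These map onto $R_{kH_0}^{\,S}$, since the elements of $\mathfrak a^k$ have order at least $kH_0$. Finally, for large $k$ the space $H^0(\mathbf P,\OO(k))$ is spanned by products of $k$ coordinates, so that $H^0(\mathcal X,\mathcal L^k)\subset V_{kH_0}$. Theorem \ref{thm:interp} follows. \qed

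\chapter{Proof of the approximation theorem}\label{ch:proof}

We return to the setting of Theorem \ref{thm:roth} and assume that its conclusion fails. We may decrease $\lambda$ slightly, keeping $\lambda>2g/\ell$. Then \eqref{eq:system} has a solution with $Q=\exp(w)$ for infinitely many positive integers $w$. From $m$ such solutions we shall build a non-zero determinant in $K$ which violates the product formula.

\section{Preparations for the proof}

\subsection{Two auxiliary lemmas}

\begin{lemma}\label{lem:trans}
Every non-zero $a\in K^g$ is transversal.
\end{lemma}

\begin{proof}
All abelian subvarieties of $A_\C$ are defined over $\Qb$. The sum of those on whose Lie algebra $a$ vanishes is a proper abelian subvariety. It is stable under $\mathrm{Gal}(\Qb/K)$, so it is zero.
\end{proof}

Fix a very ample line bundle $L$ on $A$ and a basis $(s_k)$ of its sections, all over $K$. Fix local parameters $t=(t_1,\dots,t_g)$ at the origin, defined over $K$, with $t_k=z_k+O(z^2)$. We write $z(t)\in K[[t]]^g$ for the formal logarithm, and $\gamma+t$ for the translate by $\gamma$ of the formal point with parameters $t$. The absolute values at the finite places $\mathfrak p$ are normalized by $\prod_\sigma|\sigma x|\prod_{\mathfrak p}|x|_{\mathfrak p}=1$.

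\begin{lemma}\label{lem:local}
There are numbers $C_{\mathfrak p}\geq1$, almost all equal to $1$, with the following properties.
\begin{enumerate}
\item Let $\gamma\in A(K)$, and let $s_l$ be a coordinate of largest $\mathfrak p$-adic size at $\gamma$. Then the coefficient of $t^\nu$ in $(s_k/s_l)(\gamma+t)$ has $\mathfrak p$-adic size at most $C_{\mathfrak p}^{1+|\nu|}$.
\item The coefficient of $t^\nu$ in $z_k(t)$, multiplied by the integer $|\nu|$, has $\mathfrak p$-adic size at most $C_{\mathfrak p}^{|\nu|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For almost all $\mathfrak p$ the embedded variety $A$ extends to an abelian scheme over the local ring, the $t_k$ are parameters along its zero section, and the forms $dz_k$ are regular on it. The point $\gamma$ extends to a section, along which $s_l$ does not vanish. So the expansions of $(s_k/s_l)(\gamma+t)$ and of $dz_k$ are integral.

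Let $\mathfrak p$ be one of the remaining places. The set of $\gamma\in A(K_{\mathfrak p})$ at which $s_l$ has largest size is compact. Near each of its points the function $(\gamma,t)\mapsto(s_k/s_l)(\gamma+t)$ is a convergent power series. This gives a uniform bound as in Statement 1. The expansion of $dz_k$ converges as well.

In both cases Statement 2 follows from the bound for $dz_k$, because the operator $\sum_l t_l\,\partial/\partial t_l$ multiplies the coefficient of $t^\nu$ by $|\nu|$.
\end{proof}

\subsection{Choice of the parameters}

The function
\[
s\longmapsto(1+\lambda)\exp(-2gs)-1-\lambda\exp\big(-(\ell+2g)s\big)
\]
vanishes at $0$, and its derivative there is $\lambda\ell-2g>0$. Fix $s>0$ where it is positive. By continuity there are a rational number $\theta>0$ and a real number $\rho\in(0,1)$ such that
\begin{equation}\label{eq:param}
\theta<\exp\big(-(\ell+2g)s\big),\qquad\rho<\theta\exp(\ell s),\qquad
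c_0:=(1+\lambda)\rho-1-\lambda\theta>0 .
\end{equation}
In the rest of this chapter the implied constants may depend on everything fixed so far. They do not depend on the choices which follow.

Let $m$ be a large integer and put
\[
n=g+m,\qquad J=\lfloor\exp(sm)\rfloor,\qquad S=J^\ell,\qquad v=m,\qquad w_0=mJ^2 .
\]
For large $m$ the first inequality in \eqref{eq:param} gives \eqref{eq:volume}, and the second gives
\begin{equation}\label{eq:few}
\big(3(1+\lambda)nv\big)^g\,(\rho/\theta)^m\,J^{-\ell}\leq\frac1{2m}.
\end{equation}
Next choose integers $w_1,\dots,w_m$ with $w_1\geq m^2$ which satisfy \eqref{eq:sep} and for which \eqref{eq:system} has a solution $(a_i,b_i)$ with $Q=\exp(w_i)$.

For $\mathbf j\in\{0,\dots,J-1\}^\ell$ put
\[
\gamma_{\mathbf j}=\sum_kj_k\gamma_k,\qquad u_{\mathbf j}=\sum_kj_ku_k,\qquad c_{\mathbf ji}=\sum_kj_kb_{ik}.
\]
The $S$ points $P_{\mathbf j}=(\gamma_{\mathbf j},c_{\mathbf j1},\dots,c_{\mathbf jm})$ have distinct images in $A$, and the $a_i$ are transversal by Lemma \ref{lem:trans}. So Theorem \ref{thm:interp} applies. Last of all we take a multiple $H$ of $H_0$ which is large in terms of all previous choices.

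\subsection{Table of symbols used during the proof}
\begin{center}
\begin{tabular}{ll}
$M=H/w_0$ & the degree on $A$; thus $MJ^2=H/m$\\
$N_0=\dim R_H$, \ $N=SN_0$ & the number of rows at one point, and in all\\
$(\mathbf j,\nu,\beta)$ & a row, with $v|\nu|+w\cdot\beta/\theta<H$\\
$(\mu,\alpha)$ & a column, with $|\mu|=M$ and $w\cdot\alpha\leq H$\\
$y_{\mathbf j}=(y_{\mathbf jk})$ & fixed homogeneous coordinates of $\gamma_{\mathbf j}$ in $K$\\
$B_{\mathfrak p}$, \ $B_\sigma$ & $MN_0\sum_{\mathbf j}\log|y_{\mathbf j}|_{\mathfrak p}$, \ $MN_0\sum_{\mathbf j}\log|\sigma y_{\mathbf j}|$
\end{tabular}
\end{center}
For all rows and columns, each of the quantities
\begin{equation}\label{eq:small}
MJ^2,\qquad|\nu|,\qquad|\alpha|\log J,\qquad\log N,\qquad\log H
\end{equation}
is $O(H/m)$. For the third one this holds because $|\alpha|\leq H/w_1\leq H/m^2$. The height of $\gamma_{\mathbf j}$ is $O(J^2)$, so that
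\begin{equation}\label{eq:height}
\sum_{\mathfrak p}B_{\mathfrak p}+\sum_\sigma B_\sigma=O(NH/m).
\end{equation}

\section{The determinant}

For each $\mathbf j$ choose $l$ with $y_{\mathbf jl}\neq0$ and put
\[
\Psi_{\mathbf jk}(z)=y_{\mathbf jl}\cdot(s_k/s_l)(\gamma_{\mathbf j}+\exp_Az)\in K[[z]].
\]
Consider the matrix whose entry in row $(\mathbf j,\nu,\beta)$ and column $(\mu,\alpha)$ is the coefficient of $z^\nu x^\beta$ in
\begin{equation}\label{eq:entry}
\prod_k\Psi_{\mathbf jk}(z)^{\mu_k}\ \prod_{i=1}^m\big(c_{\mathbf ji}+a_i(z)+x_i\big)^{\alpha_i}.
\end{equation}
As $M$ is large, the monomials $s^\mu X^\alpha$ span $V_H$. So by Theorem \ref{thm:interp} this matrix has rank $N$. We fix $N$ columns whose determinant $\Delta\in K$ is not zero.

\begin{lemma}\label{lem:inv}
For each $\mathbf j$, the following operations on the rows belonging to $\mathbf j$ leave $\Delta$ unchanged.
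\begin{enumerate}
\item Multiplying all series \eqref{eq:entry} by one series with constant term $1$. In particular, $\Delta$ does not depend on the choice of $l$.
\item Expanding in new coordinates, each of which differs from the corresponding old coordinate by terms of larger weight.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the monomials of $R_H$ by weight. Then both operations are given by unitriangular matrices.
\end{proof}

We may therefore use a different matrix for $\Delta$ at each place.

\section{Estimates at the places of $K$}

\subsection{The finite places}

\begin{lemma}\label{lem:finite}
$\sum_{\mathfrak p}\log|\Delta|_{\mathfrak p}\leq\sum_{\mathfrak p}B_{\mathfrak p}+O(NH/m)$.
\end{lemma}

\begin{proof}
Put $T_i=\lfloor w_i/(\theta v)\rfloor$ and $d_i=\lcm(1,\dots,T_i)$. Let $z^{(i)}(t)$ be the part of $z(t)$ of degree at most $T_i$. We expand in the coordinates $t$ and
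\[
x_i'=x_i+a_i\big(z(t)-z^{(i)}(t)\big).
\]
The added terms have weight at least $v(T_i+1)>w_i/\theta$, so Lemma \ref{lem:inv} applies. The factor with index $i$ in \eqref{eq:entry} becomes
\[
\big(c_{\mathbf ji}+a_i(z^{(i)}(t))+x_i'\big)^{\alpha_i}.
\]
Here $c_{\mathbf ji}$ and the coefficients of $a_i$ are algebraic integers.

At $\mathfrak p$ we choose $l$ such that $|y_{\mathbf jl}|_{\mathfrak p}$ is maximal. By Lemma \ref{lem:local} the entry in row $(\mathbf j,\nu,\beta)$ and column $(\mu,\alpha)$ has size at most
\[
|y_{\mathbf j}|_{\mathfrak p}^M\ C_{\mathfrak p}^{M+|\nu|}\ \prod_i|d_i|_{\mathfrak p}^{-\alpha_i}.
\]
The first two factors depend only on the row, and the last only on the column. So their product over all rows and columns bounds $|\Delta|_{\mathfrak p}$. Now sum the logarithms over $\mathfrak p$. Since $\log d_i=O(T_i)$, the last factor contributes
\[
d\sum_i\alpha_i\log d_i=O(w\cdot\alpha/v)=O(H/m)
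\]
for each column. The second factor contributes $O(H/m)$ for each row, by \eqref{eq:small}.
\end{proof}

\subsection{The conjugate embeddings}

\begin{lemma}\label{lem:conj}
If $\sigma\neq\mathrm{id}$, then $\log|\sigma\Delta|\leq B_\sigma+O(NH/m)$.
\end{lemma}

\begin{proof}
We work on the conjugate variety $A^\sigma$ and choose $l$ such that $|\sigma y_{\mathbf jl}|$ is maximal. As $A^\sigma(\C)$ is compact, there is a fixed $r_0\in(0,1]$ such that each $\sigma\Psi_{\mathbf jk}$ is holomorphic and bounded by $2|\sigma y_{\mathbf j}|$ on $|z|\leq r_0$. Moreover $|\sigma a_i|\leq1$ and $|\sigma c_{\mathbf ji}|\leq\ell J$. By Cauchy's inequality on $|z|\leq r_0$, $|x|\leq1$, each entry is at most
\[
(2|\sigma y_{\mathbf j}|)^M\,r_0^{-|\nu|}\,(\ell J+g+1)^{|\alpha|}.
\]
The determinant has $N!$ terms, and the lemma follows from \eqref{eq:small}.
\end{proof}

\subsection{The given embedding}

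\begin{lemma}\label{lem:main}
$\log|\Delta|\leq B_{\mathrm{id}}-c_0NH+O(NH/m)$.
\end{lemma}

\begin{proof}
The map $\exp_A$ has homogeneous coordinates $\Theta=(\Theta_k)$, where the $\Theta_k$ are entire theta functions and
\[
\big|\log|\Theta(z)|\big|=O(1+|z|^2).
\]
By Lemma \ref{lem:inv} we may replace $\Psi_{\mathbf jk}(z)$ with $\Theta_k(u_{\mathbf j}+z)\,y_{\mathbf jl}/\Theta_l(u_{\mathbf j})$. The constant factor has absolute value $|y_{\mathbf j}|/|\Theta(u_{\mathbf j})|$. Hence
\[
\log|\Delta|\leq B_{\mathrm{id}}+\log|\Delta'|+O(NH/m),
\]
where $\Delta'$ is formed from the coefficients of
\[
\Theta(u_{\mathbf j}+z)^\mu\prod_i\big(a_i(u_{\mathbf j}+z)+\epsilon_{\mathbf ji}+x_i\big)^{\alpha_i},\qquad
\epsilon_{\mathbf ji}=c_{\mathbf ji}-a_i(u_{\mathbf j}).
\]
By \eqref{eq:system} we have $|\epsilon_{\mathbf ji}|\leq\ell J\exp(-\lambda w_i)$.

\medskip
\textit{Expansion of the rows.} For $\tau\in\N^m$ with $w\cdot\tau\leq H$, and for a column $(\mu,\alpha)$, consider the entire function
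\[
f_{\tau,\mu,\alpha}(z)=\binom{\alpha}{\tau}\,\Theta(z)^\mu\prod_ia_i(z)^{\alpha_i-\tau_i}.
\]
It is understood to be zero unless $\tau\leq\alpha$. Put $R=3(1+\max|u_{\mathbf j}|)=O(J)$. For $\kappa\in\N^g$ let $\Phi_{\tau,\kappa}$ be the row vector whose entry in column $(\mu,\alpha)$ is $R^{|\kappa|}$ times the coefficient of $z^\kappa$ in $f_{\tau,\mu,\alpha}$. These vectors do not depend on $\mathbf j$. Since $|a_i|\leq\exp(w_i)$, Cauchy's inequality on $|z|\leq R$ and \eqref{eq:small} give
\begin{equation}\label{eq:phi}
|\Phi_{\tau,\kappa}|\leq\exp\big(H-w\cdot\tau+O(H/m)\big).
\end{equation}
By the binomial theorem, row $(\mathbf j,\nu,\beta)$ of $\Delta'$ equals
\[
\sum_{\tau\geq\beta}\ \sum_{\kappa\geq\nu}\ \binom{\tau}{\beta}\epsilon_{\mathbf j}^{\tau-\beta}\cdot R^{-|\kappa|}\binom{\kappa}{\nu}u_{\mathbf j}^{\kappa-\nu}\cdot\Phi_{\tau,\kappa}.
\]
We have $\big|\binom{\kappa}{\nu}u_{\mathbf j}^{\kappa-\nu}\big|\leq(R/3)^{|\kappa|}$ and $|\tau|\leq H/m^2$. So the coefficient of $\Phi_{\tau,\kappa}$ has absolute value at most
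\[
\exp\big(-\lambda\,w\cdot(\tau-\beta)-|\kappa|+O(H/m)\big).
\]
We combine this with \eqref{eq:phi} and with $w\cdot\beta\leq\theta H$. Thus the term with index $(\tau,\kappa)$ has norm at most
\begin{equation}\label{eq:term}
\exp\big((1+\lambda\theta)H-(1+\lambda)\,w\cdot\tau-|\kappa|+O(H/m)\big).
\end{equation}

\medskip
\textit{Expansion of the determinant.} Expand $\Delta'$ multilinearly in the rows; the series converges absolutely. A term is given by the choice of one pair $(\tau,\kappa)$ for each row. It vanishes unless these $N$ pairs are distinct.

Call a pair \textit{low} if $w\cdot\tau\leq\rho H$ and $|\kappa|\leq2(1+\lambda)H$. The number of low pairs is at most
\[
(1+o(1))\,\frac{(\rho H)^m}{m!\,w_1\cdots w_m}\,\big(3(1+\lambda)H\big)^g .
\]
By \eqref{eq:dims}, \eqref{eq:few} and $n!/m!\leq n^g$, this is at most $N/m$ when $H$ is large. A pair which is not low satisfies
\[
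(1+\lambda)\,w\cdot\tau+|\kappa|/2\geq(1+\lambda)\rho H .
\]
In a non-zero term this inequality holds for at least $(1-1/m)N$ rows. By \eqref{eq:term} and the definition of $c_0$, each term is therefore at most
\[
N!\,\exp\big(-c_0NH+O(NH/m)\big)\prod_{\text{rows}}\exp(-|\kappa|/2).
\]
The sum of $\exp(-|\kappa|/2)$ over all pairs $(\tau,\kappa)$ is at most $3^g(H+1)^m$. For large $H$ this is $\exp(O(H/m))$. Summing over all choices, we obtain $\log|\Delta'|\leq-c_0NH+O(NH/m)$.
\end{proof}

\section{End of the proof}

As $\Delta\neq0$, the product formula applies. Lemmas \ref{lem:finite}, \ref{lem:conj} and \ref{lem:main} together with \eqref{eq:height} give
\[
0=\sum_\sigma\log|\sigma\Delta|+\sum_{\mathfrak p}\log|\Delta|_{\mathfrak p}\leq NH\big(-c_0+O(1/m)\big).
\]
Neither $c_0$ nor the implied constant depends on $m$. For large $m$ this is a contradiction, and Theorem \ref{thm:roth} is proved. \qed

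\chapter{Applications and further theorems}\label{ch:appl}

\section{Proof of the density theorem}

We use the notation of Sect.~\ref{sec:dens}. The constants $c_1,c_2,\dots$ are positive and do not depend on $\xi$.

\subsection{Characters}

Choose linearly independent elements $\varphi_1,\dots,\varphi_e$ of the given ring of endomorphisms. After multiplying them by an integer, we may assume that they map $\Gamma$ into $\sum\Z\gamma_j$. Their differentials then preserve both $\Lambda$ and $\Lambda+\sum\Z u_j$.

Let $\xi\in\Lambda^\vee$ be non-zero and put $Y=|\xi|$. Then $Y\gg1$. The forms $\xi_k=\xi\circ\varphi_k$ lie in $\Lambda^\vee$ and satisfy
\[
|\xi_k|\ll Y,\qquad\|\xi_k\|_\Gamma\ll\|\xi\|_\Gamma .
\]
They are linearly independent over $\Q$, because every non-zero element of $\mathrm{End}_K(A)$ is an isogeny. Let $n_{kj}$ be an integer nearest to $\xi_k(u_j)$, and let $p_1,\dots,p_g$ be a basis of $\Lambda$. To $q\in\OO_K^e$ we attach
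\[
\xi_q=\sum_kq_k\xi_k,\qquad b_j=\sum_kq_kn_{kj}\in\OO_K,\qquad b_i'=\xi_q(p_i)\in\OO_K .
\]
There is $c_1$ such that $|\sigma q|\leq c_1/Y$ implies $|\sigma b|\leq1$ and $|\sigma b'|\leq1$.

Let $R>1$. By Minkowski's theorem there is a non-zero pair $(q,a)\in\OO_K^e\times\OO_K^g$ with
\[
|q|\leq c_2R^{g/e}Y^{d-1},\qquad|a-\xi_q|\leq R^{-1},\qquad
|\sigma q|\leq c_1/Y,\quad|\sigma a|\leq\tfrac12\quad(\sigma\neq\mathrm{id}).
\]
Indeed, the volume of this convex body is independent of $R$ and $Y$, and it is as large as we wish when $c_2$ is large.

We check that $a\neq0$ when $R$ is large. If $q$ were zero, all conjugates of the coefficients of $a$ would be less than $1$, and $a$ would be zero too. So $q\neq0$. The integral vectors $(\xi_k(p_i))_i$ are linearly independent, hence $b'\neq0$. Taking norms gives $|b'|\geq1$, and so $|\xi_q|\gg1$. Thus $a\neq0$ as soon as $R\geq c_3$.

Now $|a|\leq Q:=c_4R^{g/e}Y^d$, and
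\begin{equation}\label{eq:round}
\max_j|a(u_j)-b_j|\leq c_5\big(R^{-1}+R^{g/e}Y^{d-1}\|\xi\|_\Gamma\big).
\end{equation}
As $e\ell>2g^2$, we may fix $\lambda$ with $2g/\ell<\lambda<e/g$. We take
\[
R=c_6\,Y^{d\lambda/(1-\lambda g/e)} .
\]
If $c_6$ is large, then $R\geq c_3$, the number $Q$ exceeds the threshold of Theorem \ref{thm:roth}, and $2c_5R^{-1}\leq Q^{-\lambda}$. By that theorem the left-hand side of \eqref{eq:round} is greater than $Q^{-\lambda}$. It follows that
\[
\|\xi\|_\Gamma\geq R^{-1-g/e}\,Y^{1-d}\gg Y^{-\omega(\lambda)},\qquad
\omega(\lambda)=\frac{d(1+\lambda)}{1-\lambda g/e}-1 .
\]
As $\lambda$ tends to $2g/\ell$, the number $\omega(\lambda)$ tends to $\omega$. This proves Statement 1.

\subsection{Density}

Fix $\omega_2>\omega_1>\omega$. For large $N$ put $r=N^{-1/\omega_2}$ and $Z=N^{1/\omega_1}$. Let $\psi$ and $\chi$ be smooth non-negative functions of integral $1$, supported in the unit balls of $\R^\ell$ and $\R^g$. For $x\in\R^g$ consider
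\[
\Sigma(x)=\sum_{\mathbf n\in\Z^\ell}\ \sum_{p\in\Lambda}\psi(\mathbf n/N)\ \chi\Big(\frac{\sum_jn_ju_j+p-x}{r}\Big).
\]
By Poisson summation, $\Sigma(x)$ is a positive multiple of
\[
\sum_{\xi\in\Lambda^\vee}\widehat\chi(r\xi)\,\exp\big(-2\pi i\,\xi(x)\big)\sum_{y\in\Z^\ell}\widehat\psi\Big(N\big(y_j-\xi(u_j)\big)_j\Big).
\]
The term $\xi=0$ is $1+o(1)$. The inner sum is bounded, and $rZ$ is a positive power of $N$. So the terms with $|\xi|>Z$ contribute $o(1)$, by the rapid decay of $\widehat\chi$. For $0<|\xi|\leq Z$, Statement 1 shows that $N\|\xi\|_\Gamma$ is at least a fixed positive power of $N$. These terms contribute $o(1)$, by the rapid decay of $\widehat\psi$.

Hence $\Sigma(x)>0$ for all $x$ once $N$ is large. So every point of $\R^g/\Lambda$ is within $r$ of a point $\sum n_j\gamma_j$ with $|\mathbf n|\leq N$. The height of this point is $O(N^2)$, and Statement 2 follows.

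\subsection{Discrepancy}

Modulo torsion, $\Gamma^o(h)$ is the set of integral points in an ellipsoid in $\R^\ell$ whose axes have length about $h^{1/2}$. Given $\xi\neq0$, choose $j$ with $\|\xi(u_j)\|=\|\xi\|_\Gamma$. We sum the character $\xi$ along the lines parallel to the $j$-th axis. Each line gives a geometric series, bounded by $\|\xi\|_\Gamma^{-1}$. So the mean value of the character on $\Gamma^o(h)$ is $O(h^{-1/2}|\xi|^{\omega+\varepsilon})$. The inequality of Erd\H{o}s, Tur\'an and Koksma now gives
\[
D_\Gamma(h)\ll Z^{-1}+h^{-1/2}Z^{\omega+\varepsilon}(\log 2Z)^g
\]
for every $Z\geq1$. The choice $Z=h^{1/(2\omega+2)}$ yields Statement 3. Theorem \ref{thm:main} is proved. \qed

\section{Weil restrictions}

Restriction of scalars to $\Q$ shows that the exponent grows linearly with the rank over every real number field.

\begin{corollary}\label{cor:res}
Let $\Gamma=A(K)$ have rank $\ell>2g^2d^2$. Then $\eta_\Gamma(h)\ll h^{-\kappa+\varepsilon}$ with
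\[
\kappa=\frac{\ell-2g^2d^2}{4gd(gd+1)} .
\]
\end{corollary}

\begin{proof}
The Weil restriction of $A$ to $\Q$ has dimension $gd$ and rank $\ell$. So it has a $\Q$-simple abelian subvariety $B$ whose dimension $g_1\leq gd$ and rank $\ell_1$ satisfy $\ell_1/g_1\geq\ell/(gd)$. Theorem \ref{thm:main} applies to $B$ with the exponent
\[
\frac{\ell_1/g_1-2g_1}{4(g_1+1)}\geq\kappa .
\]
By the universal property of the Weil restriction, the projection $B_K\to A$ is non-zero. Hence it is surjective. It maps $B(\R)^o$ onto $A(\R)^o$ and $B(\Q)$ into $A(K)$. It multiplies distances and heights by at most a constant.
\end{proof}

The next corollary concerns complex points, which is the setting of \cite{Momot}.

\begin{corollary}\label{cor:complex}
Let $A$ be a simple abelian variety of dimension $g$ over $\Qb$ which is not isogenous to an abelian variety defined over $\Qb\cap\R$. Let $\Gamma\subset A(\Qb)$ be finitely generated of rank greater than $8g^2$. Then there is $\kappa>0$ such that every point of $A(\C)$ lies within $O(h^{-\kappa})$ of a point of $\Gamma$ of height at most $h$.
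\end{corollary}

\begin{proof}
Let $F$ be a non-real Galois number field over which $A$ and $\Gamma$ are defined, and put $K=F\cap\R$. Let $\mathcal N$ be the Weil restriction of $A$ from $F$ to $K$. Then $\mathcal N(\R)=A(\C)$ and $\mathcal N(K)=A(F)$. Over $F$ it is the product of $A$ and its complex conjugate. A proper non-zero abelian subvariety of $\mathcal N$ would therefore become isogenous to $A$, and this is excluded. So $\mathcal N$ is simple over $K$, of dimension $2g$, and Theorem \ref{thm:main} applies.
\end{proof}

\section{On the conjectures of Mazur and Momot in small rank}\label{sec:small}

For small rank our method gives no rate. Density itself follows from the statement below, which is part of the results announced in \cite{OAIper}. We quote it following \cite[Sect.~4]{Xiang}. We have not checked its proof, and so we keep it as a hypothesis.

\begin{center}
\begin{tabular}{lp{12cm}}
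(P) & \textit{Let $M$ be a $1$-motive over $\Qb$, and let $\mathcal P(M)$ be the field generated over $\Qb$ by its periods. Then the transcendence degree of $\mathcal P(M)$ is the dimension of the Mumford--Tate group of $M$.}
\end{tabular}
\end{center}

\begin{prop}\label{prop:mazur}
Assume \textup{(P)}. Let $A$ be an abelian variety over $\Qb\cap\R$ and let $\Gamma\subset A(\Qb\cap\R)$ be finitely generated. Let $B$ be the identity component of the Zariski closure of $\Gamma$. Then the closure of $\Gamma$ in $A(\R)$ has identity component $B(\R)^o$. In particular, Conjecture \ref{con:mazur} holds.
\end{prop}

\begin{proof}
Passing to a subgroup of finite index, we may assume that $B=A$ and $\Gamma\subset A(\R)^o$. Let $\xi\in\Lambda^\vee$ be a character which is trivial on $\Gamma$. We must show that $\xi=0$. The coefficients of $\xi$ lie in $\mathcal P(A)$, since $\xi$ takes integral values on a basis of $\Lambda$.

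Let $\gamma\in\Gamma$. After passing to a multiple, the Zariski closure $B_\gamma$ of $\Z\gamma$ is connected, and $\gamma$ has a real logarithm $u\in\Lie B_\gamma$. Let $M=[\Z\to A]$ be the $1$-motive given by $\gamma$. By Andr\'e \cite[Prop.~1]{Andre}, the dimension of the Mumford--Tate group of $M$ exceeds that for $A$ by $2\dim B_\gamma$. The field $\mathcal P(M)$ is generated over $\mathcal P(A)$ by $2\dim B_\gamma$ integrals of the first and second kind. Those of the first kind are the coordinates of $u$ in $\Lie B_\gamma$. By (P) they are algebraically independent over $\mathcal P(A)$.

The relation $\xi(u)\in\Z$ therefore forces $\xi$ to vanish on $\Lie B_\gamma$. The varieties $B_\gamma$ generate $A$, so $\xi=0$.
\end{proof}

This gives Conjectures 1.2.2 and 1.2.3 of \cite{Momot} for finitely generated groups.

\begin{corollary}
Assume \textup{(P)}. Let $A$ be simple over $\Qb$ and let $\Gamma\subset A(\Qb)$ be finitely generated and infinite. If $\Gamma$ is not dense in $A(\C)$, then there are an abelian variety $A'$ over $\Qb\cap\R$ and an isogeny $A\to A'_{\Qb}$ which maps $\Gamma$ onto a dense subgroup of $A'(\R)^o$.
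\end{corollary}

\begin{proof}
View $\Gamma$ as a group of real points of the Weil restriction $\mathcal N$ of $A$. Let $A'\neq0$ be the identity component of its Zariski closure. By Proposition \ref{prop:mazur} we have $A'\neq\mathcal N$. So the projection $A'_{\Qb}\to A$ is an isogeny. A suitable multiple of its inverse has the required property.
\end{proof}

\section{A counterexample for commutative group varieties}

Conjecture 1.2.6 of \cite{Momot} concerns a commutative group variety $G$ over $\Qb$ and a connected proper real-analytic submanifold $C\subset G(\C)$. It is assumed that $C$ has a dense subgroup $\Gamma$ of algebraic points, each non-trivial element of which generates a Zariski-dense subgroup of $G$. The conjecture asserts that there is a surjective homomorphism $G\to G'_{\Qb}$ which maps $C$ onto $G'(\R)$, where $G'$ is defined over $\Qb\cap\R$ and has positive dimension.

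The following counterexample is unconditional. It uses the well-known skew-symmetric matrix of logarithms; compare Roy \cite{Roy}.

\begin{prop}
The conjecture fails for $G=\mathbb{G}_m^3$, even if one only asks that $C$ be mapped into $G'(\R)$.
\end{prop}

\begin{proof}
Put $\mathbf l=(\log2,\log3,\log5)$. Choose nine multiplicatively independent numbers $\zeta_{kj}\in\Q(i)$ of absolute value $1$. For $x\in\Z^3$ define $\gamma(x)\in G(\Qb)$ by
\[
\gamma(x)_k=\exp\big((x\times\mathbf l)_k\big)\prod_j\zeta_{kj}^{x_j}\qquad(k=1,2,3),
\]
where $\times$ is the vector product. For $x\neq0$ the three coordinates are multiplicatively independent. So $\gamma(x)$ generates a Zariski-dense subgroup.

Let $C_1$ be the closure of $\gamma(\Z^3)$. By Kronecker's theorem the vectors $x\times\mathbf l$ are dense in the plane $\mathbf l^\perp$. The coordinatewise map $\log|\cdot|$ is proper, so it maps $C_1$ onto this plane, with compact kernel. Hence the identity component $C$ of $C_1$ has finite index in $C_1$. It is a proper submanifold of $G(\C)$, and $\Gamma=C\cap\gamma(\Z^3)$ is dense in it.

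Suppose that a surjective homomorphism maps $C$ into $G'(\R)$. Then $G'$ is a torus. Pull back a non-trivial character of $G'$ and its complex conjugate. We obtain non-zero $y,y'\in\Z^3$ such that $\gamma^{y'}$ is the complex conjugate of $\gamma^{y}$ for all $\gamma\in\Gamma$. Comparing arguments gives $y'=-y$. Comparing absolute values then gives $y\cdot(x\times\mathbf l)=0$ for all $x$ in a subgroup of finite index in $\Z^3$. So $y$ is proportional to $\mathbf l$, which is impossible.
\end{proof}

\end{document}
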